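\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\en}{\mathfrak e}
\newcommand{\id}{\operatorname{id}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\begin{document}
\title[Cavity collapse onto knots]{Cavity collapse onto arbitrary knots and prescribed energy concentration for the free-boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-time collapse of tubular cavities for the three-dimensional incompressible free-boundary Euler equations without surface tension. The known construction, due to Luo and Yang, is axisymmetric: the cavity shrinks onto a circle and energy concentrates uniformly along it. We remove the symmetry. Every real-analytic knot or link is the collapse set of a smooth potential flow, and the concentrated kinetic energy may have any positive analytic density along it. The terminal outer domain and the residual potential flow can also be prescribed, and gravity is allowed. We determine the leading behavior of the radius, the velocity and the pressure. As a consequence, a cavity can change its knot type along a weak solution that conserves energy and is smooth except at one instant.
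\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the motion of an ideal liquid surrounded by vacuum:
\begin{equation}\label{euler}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=-g\nabla x_3,\qquad \nabla\cdot u=0,&\text{in }\Omega_t,\\
u\cdot n=\mathscr U,\qquad p=0,&\text{on }\partial\Omega_t.
\end{cases}
\end{equation}
Here $\Omega_t\subset\R^3$ is a bounded domain, $n$ is its outer normal, $\mathscr U$ is the normal velocity of its boundary, and $g\in\R$ is the gravity constant. The boundary consists of an outer part $\Gamma_t^+$ and the wall $\Gamma_t^-$ of a thin tubular cavity. We ask which curves such a cavity can collapse onto in finite time.

There are two obstacles once the curve is not a circle. First, different cross-sections of the tube interact through a nonlocal operator, and this interaction is smaller than the local dynamics only by a logarithm. Its thin-tube approximation has the symbol $\log(1/(a|k|))$, where $a$ is the radius and $k$ the axial frequency, and this symbol changes sign at $|k|\sim1/a$. Second, the curvature of the core line deforms the cross-sections, and deformations grow relative to $a$ as the tube closes.

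\subsection{Historical works}

\subsubsection{Well-posedness and self-intersection}
Local well-posedness of \eqref{euler} was proved by Wu \cite{Wu} for irrotational water waves, and by Lindblad \cite{Li} and Coutand and Shkoller \cite{CS07} with vorticity under the Taylor sign condition. Splash singularities, in which a regular boundary touches itself, were constructed in \cite{CCFGG,CS14}. Luo and Yang \cite{LY1} treated ideal magnetohydrodynamics with surface tension. They prescribe the singular terminal state, approximate it by regular states, solve backward on a time interval independent of the approximation, and extract a limit. We follow this scheme. In our setting the curvature and the velocity of the approximating states are not uniformly bounded, so the uniform estimates must be of a different kind.

\subsubsection{Cavity collapse}
The radial collapse of a spherical cavity goes back to Rayleigh \cite{Ra}. Chen, Walsh and Wheeler \cite{CWW} constructed self-similar imploding hollow vortices in the plane. The closest result to ours is \cite[Theorem 1.1]{LY2}. There Luo and Yang construct axisymmetric potential flows, with or without surface tension, in which a toroidal cavity collapses onto a circle. They prescribe the outer solid torus and the total concentrated energy, which is distributed uniformly on the circle, and they prove the law $a\sim c\,|t|^{1/2}|\log|t||^{-1/4}$. Their proof also evolves thin regular tubes backward in time. Flows with vorticity are considered in the companion paper \cite{LY3}.

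\subsubsection{Slender cavities and the role of symmetry}
The logarithmic law appears in the formal analysis of bubble pinch-off in \cite{Go}, and nonlocal line-source models for slender cavities were studied in \cite{EFLS}. Azimuthal perturbations of a closing cylindrical cavity keep an essentially constant amplitude, so they eventually become as large as the radius \cite{SKZN}. A collapse without symmetry therefore cannot be expected from a forward stability argument. To our knowledge, it was not known whether a cavity can collapse onto any closed curve other than a circle, or with a nonconstant energy density.

\medskip\noindent\textbf{Main contributions.}
\begin{enumerate}[label={\rm(\roman*)},itemsep=2pt]
\item We show that every analytic link, with every positive analytic energy density, is attained by a collapse. No symmetry is imposed on the link or on the outer boundary.
\item We prove estimates for the Dirichlet problem outside a thin curved tube that lose exactly one derivative and are uniform as the radius tends to zero.
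\item We construct energy-conserving weak solutions along which the knot type of the cavity changes.
\end{enumerate}

\subsection{Main results}
\noindent\textbf{Terminal data.} Let $\Omega_*\subset\R^3$ be a bounded domain with real-analytic boundary $\Gamma_*$ and Dirichlet Green function $\mathcal G$. Let $\Phi_*$ be harmonic in a neighborhood of $\overline{\Omega_*}$. Let $\gamma\subset\Omega_*$ be a finite union of disjoint, embedded, closed real-analytic curves, and let $\en>0$ be real-analytic on $\gamma$. For $x$ near $\gamma$, denote by $x'$ the nearest point of $\gamma$, and set $d=|x-x'|$. Throughout, $\Lambda=\log(1/|t|)$.

\begin{theorem}[Collapse onto a prescribed link]\label{thm1}
For all such data and all $g\in\R$, system \eqref{euler} has a smooth potential solution on an interval $[-T,0)$. The surfaces $\Gamma_t^\pm$ are real-analytic, embedded and disjoint, and the following statements hold as $t\nearrow0$.
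\begin{enumerate}[label={\rm(\arabic*)},itemsep=2pt]
\item $\Gamma_t^+$ converges smoothly to $\Gamma_*$. The wall $\Gamma_t^-$ is the graph $\{x'+a(t,x',\nu)\nu\}$ over the unit normal bundle of $\gamma$, where
\[
a=2^{3/4}\big(\en(x')/\pi\big)^{1/4}\,|t|^{1/2}\Lambda^{-1/4}\big(1+O(\Lambda^{-1/2})\big).
\]
The relative error is $O(\Lambda^{-1/2})$ in every $C^l$ norm.
\item $u\to\nabla\Phi_*$ locally uniformly in $\Omega_*\setminus\gamma$, and in the fluid near $\gamma$,
\[
u=-\Big(\frac{2\en(x')}{\pi\Lambda}\Big)^{1/2}\frac{x-x'}{d^2}+O\Big(1+\frac1{\Lambda d}\Big).
\]
In particular, $\|u\|_{L^\infty(\Omega_t)}$ is comparable to $|t|^{-1/2}\Lambda^{-1/4}$.
\item In the sense of measures,
\[
\tfrac12|u|^2\mathbf 1_{\Omega_t}\,dx\rightharpoonup\tfrac12|\nabla\Phi_*|^2\mathbf 1_{\Omega_*}\,dx+\en\,\mathcal H^1|_\gamma .
\]
\item Locally uniformly in $\Omega_*\setminus\gamma$,
\[
|t|\Lambda^{3/2}p(t,x)\to\int_\gamma\mathcal G(x,\cdot)\sqrt{2\pi\en}\,d\mathcal H^1.
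\]
\end{enumerate}
\end{theorem}

For a circle and constant $\en$, the constants in (1) and (4) agree with those of \cite{LY2}. Since $-\Delta p=|\nabla u|^2$, Hopf's lemma gives the Taylor sign condition for every $t<0$. The singularity thus forms within the well-posed regime.

The limiting domain and velocity do not depend on $(\gamma,\en)$. This leads to our second result.

\begin{theorem}[Change of knot type]\label{thm2}
Fix $\Omega_*,\Phi_*,g$, and let $(\gamma^-,\en^-)$ and $(\gamma^+,\en^+)$ be two pairs as above. The solution of Theorem \ref{thm1} for $(\gamma^-,\en^-)$ has a continuation to an interval $(-T,T)$ that is a smooth potential flow for $t>0$, with a cavity that is a thin tube around $\gamma^+$. Extend $u$ and $p$ by zero, and put $\varrho=\mathbf 1_{\Omega_t}$ and $\mathcal E=\varrho(\frac12|u|^2+gx_3)$. Then, in $\mathcal D'((-T,T)\times\R^3)$,
\begin{gather*}
\partial_t\varrho+\nabla\cdot u=0,\qquad \partial_tu+\nabla\cdot(u\otimes u)+\nabla p=-g\varrho\nabla x_3,\\
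\partial_t\mathcal E+\nabla\cdot\big((\mathcal E+p)u\big)=\delta_{t=0}\otimes\big(\en^+\mathcal H^1|_{\gamma^+}-\en^-\mathcal H^1|_{\gamma^-}\big).
\end{gather*}
\end{theorem}

If $\int_{\gamma^+}\en^+=\int_{\gamma^-}\en^-$, the total energy is the same at all times $t\ne0$, whatever the two link types are. If $\gamma^+=\gamma^-$ and $\en^+\le\en^-$, the local energy inequality holds. Neither condition selects a unique continuation.

\begin{remark}
We do not treat surface tension or smooth non-analytic data. Both are covered by \cite{LY2} in the axisymmetric class. We also make no claim of stability.
\end{remark}

\subsection{Strategy for constructing collapsing solutions}
We reverse time, so that the cavity opens from $\gamma$ at $t=0$.

\step{Step 1. The approximating tubes.} We parametrize $\gamma$ at a speed proportional to the expected radius, which makes the leading elliptic operator translation invariant. The main part of the flow is generated by a line source, as in slender-body theory \cite{KR,EFLS}. We evaluate the nonlocal part of its potential at a radius that is a small power of $t$. This removes the change of sign of the symbol and gives an ordinary differential equation in a Banach algebra. Its exact solution leaves a residual that is a power of $t$.

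\step{Step 2. Uniform elliptic estimates.} We compare the normal derivative on the tube with the planar operator $-|D_\theta|$. The difference is the sum of a bounded term of size $1/\Lambda$ and a first-order term that is polynomially small.

\step{Step 3. A uniform existence time.} We start the exact equations from the regular tube at time $\lambda>0$. In the opening direction the planar linearized system has a nonincreasing energy, up to an arbitrarily small power of $t$. The remaining terms are absorbed by a decreasing radius of analyticity.

\step{Step 4. Compactness.} We let $\lambda\to0$ and read off the asymptotics.

\medskip
The analytic tools are classical: Wiener norms as in \cite{DR}, energies with a moving radius as in \cite{FT}, Angenent's parameter trick \cite{An}, and the iteration of Nirenberg and Nishida \cite{Nir,Nis}. We prove the versions that we need. Otherwise we use only the standard theory of the Dirichlet problem in smooth domains.

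\medskip\noindent\textbf{Structure of the paper.} Sections \ref{sec2}, \ref{sec3} and \ref{sec4} carry out Steps 1, 2 and 3. Both theorems are proved in Section \ref{sec5}.

\section{Geometric setup for the collapse singularity}\label{sec2}

System \eqref{euler} is invariant under $(t,u)\mapsto(-t,-u)$. We therefore work on $0<t\le T$ and look for $u=\nabla\Phi$ with
\begin{equation}\label{pot}
\Delta\Phi=0\ \text{ in }\Omega_t,\qquad \partial_n\Phi=\mathscr U,\quad \Phi_t+\tfrac12|\nabla\Phi|^2+gx_3=0\ \text{ on }\partial\Omega_t.
\end{equation}
Then $p=-\Phi_t-\frac12|\nabla\Phi|^2-gx_3$. The time $T$ will be decreased finitely many times. No constant depends on $t$ or $\lambda$.

\subsection{Tubular coordinates}
Set $b=(2\en/\pi)^{1/4}$, and parametrize each component of $\gamma$ so that $|\gamma'(s)|=b$. The parameter $s$ ranges over a finite union of circles. Fourier series are taken on each circle and norms are summed over the circles. We suppress the index of the component.

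Projecting a fixed direction that is nowhere tangent to $\gamma$ gives an analytic orthonormal normal frame $\nu_1,\nu_2$. Put
\[
\nu=\nu_1\cos\theta+\nu_2\sin\theta,\qquad Y(r,\theta,s)=\gamma(s)+rb(s)\nu(\theta,s),\qquad \ell=\log r,\qquad D=(\partial_\ell,\partial_\theta,r\partial_s).
\]
For $r\le r_1$ with $r_1$ small, these are coordinates on a compact neighborhood $\mathcal K\subset\Omega_*$ of $\gamma$, and $d=rb$.

The vectors $D_iY/(rb)$ are $\nu$, $\partial_\theta\nu$ and $\gamma'/b+O(r)$. Let $G=I+O(r)$ be the inverse of their Gram matrix, and let $J=1+O(r)$ be the modulus of their determinant. Then
\begin{equation}\label{metric}
\begin{gathered}
\nabla F_1\cdot\nabla F_2=(rb)^{-2}G(DF_1,DF_2),\\
(rb)^2\Delta=(bJ)^{-1}D_i\,bJG^{ij}D_j=D_1^2+D_2^2+D_3^2+r\,(c^{ij}D_iD_j+c^iD_i).
\end{gathered}
\end{equation}
All coefficients are analytic in $(r,\theta,s)$, including at $r=0$.

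\subsection{Line potentials}
For a function $Q$ on $\gamma$, define
\[
V_0[Q](x)=-\frac12\int_\gamma\frac{Q\,d\mathcal H^1}{|x-\cdot\,|},\qquad V[Q](x)=-2\pi\int_\gamma\mathcal G(x,\cdot)\,Q\,d\mathcal H^1 .
\]
Let $\mathscr B_\rho$ be the Banach algebra of bounded periodic holomorphic functions on $|\operatorname{Im}s|<\rho$. Write $\mathbf e_1=(1,0,0)$.

\begin{lemma}\label{line}
Let $r_1,\rho_1$ be small, $\rho\in\{\rho_1,2\rho_1\}$ and $Q\in\mathscr B_\rho$. As a function of $(\ell,\theta,s)$, $V[Q]$ extends holomorphically to
\[
\operatorname{Re}\ell<\log r_1,\qquad|\operatorname{Im}\ell|<\tfrac14,\qquad|\operatorname{Im}\theta|<2\rho_1,\qquad|\operatorname{Im}s|<\rho,
\]
and $|V[Q]|\le C|\ell|\,\|Q\|_{\mathscr B_\rho}$ there. If moreover $|\operatorname{Im}s|<\rho/2$, then
\begin{equation}\label{DV}
|DV[Q]-Q(s)\mathbf e_1|\le C|r|^{1/2}\|Q\|_{\mathscr B_\rho}.
\end{equation}
\end{lemma}

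\begin{proof}
Normalize $\|Q\|_{\mathscr B_\rho}=1$. On the component under consideration, write the integration variable as $s+\sigma$ with $\sigma$ real, and fix a small $\sigma_0>0$.

The function $V-V_0$, the contribution of the other components, and the contribution of $|\sigma|\ge\sigma_0$ are bounded and holomorphic in $(r,\theta,s)$ near $r=0$. At $r=0$ they do not depend on $\theta$. Their $D$-derivatives are therefore $O(|r|)$ on the smaller strip.

For $|\sigma|\le\sigma_0$, since $\nu\cdot\gamma'=0$, the squared distance from $Y$ to $\gamma(s+\sigma)$ is
\[
\Xi=b(s)^2\big(r^2+\sigma^2(1+\sigma c_1(s,\sigma)+rc_2(\theta,s,\sigma))\big),
\]
with $c_1,c_2$ bounded and holomorphic. As $|\arg r|<\frac14$, we have $|r^2+\sigma^2|\ge c(|r|^2+\sigma^2)$. Hence the kernel $\mathsf k=b(s+\sigma)\Xi^{-1/2}$ satisfies
\[
|\mathsf k|\le\frac{C}{|r|+|\sigma|},\qquad
\Big|\partial_\ell\mathsf k+\frac{r^2}{(r^2+\sigma^2)^{3/2}}\Big|+|\partial_\theta\mathsf k|\le\frac{C|r|}{|r|+|\sigma|}.
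\]
The first bound gives $|V|\le C|\ell|$, and Cauchy's estimate in $s$ then gives $|D_3V|\le C|r\ell|$ on the smaller strip. On that strip $Q(s+\sigma)=Q(s)+O(|\sigma|)$. Since $\int_\R r^2(r^2+\sigma^2)^{-3/2}d\sigma=2$, the second bound gives $|D_1V-Q|+|D_2V|\le C|r\ell|$.
\end{proof}

Let $0<\kappa\le1/64$, to be fixed below, and define
\[
K_tQ=V[Q](\log t^{16\kappa},0,\cdot)-Q\log t^{16\kappa}.
\]
Apply Lemma \ref{line} and integrate \eqref{DV}. For small $t$, with $C$ independent of $\kappa$, this gives
\begin{gather}
\|K_t\|_{\mathscr B_{\rho_1}\to\mathscr B_{\rho_1}}\le C\kappa\Lambda,\qquad\|K_tb^2\|_{\mathscr B_{\rho_1}}\le C,\label{K1}\\
|V[Q]-\ell Q-K_tQ|\le Ct^{8\kappa}\|Q\|_{\mathscr B_{\rho_1}}\quad\text{if }\operatorname{Re}\ell\le\log t^{16\kappa},\ |\operatorname{Im}s|<\rho_1/2.\label{K2}
\end{gather}
For the second bound in \eqref{K1} we used $b^2\in\mathscr B_{2\rho_1}$.

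\subsection{Approximate fluid domains}
The approximate flow has the cavity $\{r^2<A(t,s)\}$ and the potential
\[
\bar\Phi=\Phi_*+V[Q],\qquad Q=b^2q(t,s).
\]
We impose on $A$ and $q$ the leading parts of the two boundary conditions in \eqref{pot}:
\begin{equation}\label{red}
A_t=2q,\qquad \tfrac12Q_t\log A+K_tQ_t+\frac{Qq}{2A}=0.
\end{equation}

\begin{proposition}\label{back}
If $\kappa$ and then $T$ are small, \eqref{red} has a solution in $C^1((0,T];\mathscr B_{\rho_1})$ that is real for real $s$ and satisfies
\[
tq_t=\tfrac12\Lambda^{-3/2}(1+h),\qquad q=\Lambda^{-1/2}(1+h_1),\qquad A=2t\Lambda^{-1/2}(1+h_2).
\]
Here $h,h_1,h_2=O(\Lambda^{-1/2})$ and $h_2-h_1=O(\Lambda^{-1})$ in $\mathscr B_{\rho_1}$.
\end{proposition}

\begin{proof}
Take $h$ as the unknown, in the unit ball of continuous functions for the norm $\|h\|_*=\sup_t\Lambda^{1/2}\|h(t)\|_{\mathscr B_{\rho_1}}$. Define $q=\int_0^tq_t$ and $A=2\int_0^tq=2tq-2\int_0^t\tau q_t(\tau)\,d\tau$. Then
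\[
h_1=\frac{\Lambda^{1/2}}2\int_0^t\Lambda(\tau)^{-3/2}h\,\frac{d\tau}\tau,\qquad
h_2-h_1=-\frac{\Lambda^{1/2}}{2t}\int_0^t\Lambda(\tau)^{-3/2}(1+h)\,d\tau.
\]
Thus $\|h_1\|_*\le\frac12\|h\|_*$. Also $h_2-h_1=O(\Lambda^{-1})$, and it depends on $h$ with Lipschitz constant $O(1/\Lambda(T))$ in $\|\cdot\|_*$. The second equation in \eqref{red} is equivalent to
\[
h=\frac{(1+h_1)^2}{1+h_2}-1-\frac1\Lambda\Big(\log\frac{\Lambda^{1/2}}{2(1+h_2)}-2b^{-2}K_tb^2\Big)(1+h).
\]
The quotient on the right equals $(1+h_1)\big(1+(h_1-h_2)/(1+h_2)\big)$. By \eqref{K1}, the right side therefore has Lipschitz constant at most $\frac12+C\kappa+o(1)$ as $T\to0$. At $h=0$ it is $O(\Lambda^{-1}\log\Lambda)$, which is $o(1)$ in $\|\cdot\|_*$. The contraction principle applies.
\end{proof}

From now on $\kappa$ is fixed. We set
\[
\ep=(2t)^{1/2}\Lambda^{-1/4},\qquad\bar\eta=\tfrac12\log(1+h_2),\qquad\alpha=\frac{tq}A,\qquad\beta=\frac{tq_t}q .
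\]
Then $A^{1/2}=\ep e^{\bar\eta}$, and in $\mathscr B_{\rho_1}$,
\begin{equation}\label{ab}
\bar\eta=O(\Lambda^{-1/2}),\qquad\alpha-\tfrac12=O(\Lambda^{-1}),\qquad\beta=O(\Lambda^{-1}).
\end{equation}

\section{Uniform estimates on approximating domains}\label{sec3}

\subsection{Analytic norms on the tube}
Let $\xi=(m,k)$ be the Fourier variable dual to $(\theta,s)$, and let $\langle\xi\rangle=1+|\xi|$. We use the weights
\[
\omega(\xi)=\langle\xi\rangle^je^{\rho|\xi|},\qquad j\in\{0,1\},\quad0\le\rho\le2\rho_0,
\]
where $\rho_0\le\min(1,\rho_1/8)$ is chosen below. All constants are uniform in $j$ and $\rho$. Set
\[
[f]=\sum_\xi\omega(\xi)|\hat f(\xi)|,\qquad\|f\|=\sum_\xi\omega(\xi)\langle\xi\rangle|\hat f(\xi)|.
\]
Both are algebra norms. Both are controlled by the supremum of $f$ on any fixed strip wider than $2\rho_0$. Hence, by Taylor expansion in $\zeta$, a bounded holomorphic function $F(\zeta,\theta,s)$ on a disc times such a strip defines a bounded holomorphic map $f\mapsto F(f,\theta,s)$ on a small ball of either algebra. All compositions below are understood in this way.

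\subsection{The outer boundary}
Let $\Pi$ be the nearest-point projection onto $\Gamma_*$. For small $z\in\R^3$, the map $\Pi_z(x)=\Pi(x+z)$ is an analytic diffeomorphism of $\Gamma_*$. Let $\mathscr O^l_\rho$ consist of the functions $f$ for which $z\mapsto f\circ\Pi_z$ extends to a bounded holomorphic map from $\{z\in\mathbb C^3:|z|<\rho\}$ to $H^l(\Gamma_*)$. We give it the supremum norm.

Elements of $\mathscr O^l_\rho$ are real-analytic. For small $\rho$, the space contains the coordinate functions and $\Phi_*$. The tangential gradient of $f\circ\Pi_z$ in $x$ is the tangential projection of its gradient in $z$. Cauchy's estimate therefore gives
\begin{equation}\label{cauchy}
\|f\|_{\mathscr O^{l+1}_{\rho'}}\le\frac C{\rho-\rho'}\|f\|_{\mathscr O^l_\rho},\qquad\rho'<\rho.
\end{equation}
By the theorems of Rellich and Montel, the inclusion $\mathscr O^l_\rho\subset\mathscr O^l_{\rho'}$ is compact.

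Let $X:\Gamma_*\to\R^3$ be close to the identity in $H^{7/2}$, and let $\psi\in H^{7/2}(\Gamma_*)$. Let $\Psi$ be bounded and harmonic in a fixed neighborhood of $\Gamma_*$. Denote by $\mathsf H$ the harmonic function in the domain bounded by $X(\Gamma_*)$ that satisfies $(\mathsf H+\Psi)\circ X=\psi$. Put $\mathscr V=\nabla(\mathsf H+\Psi)\circ X$. Extend $X-\id$ by a fixed bounded linear operator into $H^4(\Omega_*)$, with support away from $\mathcal K$, and call the resulting diffeomorphism $\Theta$.

\begin{lemma}\label{outer}
The functions $\mathsf H\circ\Theta\in H^4(\Omega_*)$ and $\mathscr V\in H^{5/2}(\Gamma_*)$ extend holomorphically to complex $X$ near $\id$ in $H^{7/2}$. They are linear and uniformly bounded in $(\psi,\Psi)$. If $\rho_0$ is small and $\rho\le2\rho_0$, the same holds for $\mathscr V$ with $H^{7/2},H^{5/2}$ replaced by $\mathscr O^{7/2}_\rho,\mathscr O^{5/2}_\rho$.
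\end{lemma}

\begin{proof}
The pulled-back Laplace equation has the form $\nabla\cdot(\mathsf A\nabla\,\cdot\,)=0$. The matrix $\mathsf A-I$ is small in the algebra $H^3(\Omega_*)$ and is holomorphic in $X$. The Dirichlet problem for $\Delta$ defines an isomorphism $H^4\to H^2\times H^{7/2}$. The compositions $\Psi\circ X$ and $\nabla\Psi\circ X$ are holomorphic in $X$, because $\Psi$ is analytic. A Neumann series gives the first statement.

For real $z$, invariance under reparametrization gives
\[
\mathscr V(X,\psi,\Psi)\circ\Pi_z=\mathscr V(X\circ\Pi_z,\psi\circ\Pi_z,\Psi).
\]
This holds first for real data, and then for complex data by analytic continuation. The right side is bounded and holomorphic in $z$ and in the data, which proves the second statement.
\end{proof}

\subsection{The exterior of a thin tube}
Let $0<r_0\le\min(1,r_1/2)$, and set
\[
L=\log(r_0/\ep),\qquad r'=\ep e^y\quad(0\le y\le L),\qquad D'=(\partial_y,\partial_\theta,r'\partial_s).
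\]
For small $t$, $L$ is comparable to $\Lambda$. For functions of $(y,\theta,s)$, define
\[
[\phi]_p=\sum_\xi\omega(\xi)\|\hat\phi(\cdot,\xi)\|_{L^p(0,L)},\qquad\nn{\phi}=[D'\phi]_\infty+[D'D'\phi]_1.
\]
Then $[\phi_1\phi_2]_p\le[\phi_1]_\infty[\phi_2]_p$. We begin with the model operator $\mathscr P=\partial_y^2+\partial_\theta^2+r'^2\partial_s^2$.

\begin{lemma}\label{model}
Let $L\ge1$. The solution of $\mathscr P\phi=F$ with $\phi=0$ at $y=0,L$ satisfies $\nn\phi\le C[F]_1$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
It suffices to treat one mode, $\phi''-(m^2+k^2r'^2)\phi=F$, with $\|F\|_{L^1}=1$. Put $M(y)=|m|+|k|r'$, so that $0\le M'\le M$. Multiplying by a regularization of $\bar\phi/|\phi|$ gives $\int(m^2+k^2r'^2)|\phi|\le1$. Hence $\int|\phi''|\le2$. Since $\phi'$ has mean zero, $|\phi'|\le2$. It remains to bound $\sup M|\phi|$ and $\int M(|\phi'|+|\phi|)$.

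Suppose $M(y)\ge1$. Choose an interval $I_y\subset[0,L]$ of length $1/M(y)$ containing $y$. On it $M$ is comparable to $M(y)$, so
\[
M|\phi|(y)+|\phi'|(y)\le C\int_{I_y}\big(|\phi''|+M^2|\phi|\big).
\]
This bounds $M|\phi|$. Multiplying by $M(y)$ and using Fubini's theorem bounds $\int_{\{M\ge1\}}(M|\phi'|+M^2|\phi|)$.

If the set $\{M<1\}$ is nonempty, then $m=0$, and this set is an interval with endpoints $0$ and $y_*$. Either $y_*=L$ or $M(y_*)=1$. In both cases $|\phi(y_*)|\le C$. On this interval $M\le e^{y-y_*}$ and $|\phi|\le C(1+y_*-y)$, which gives the remaining bounds.
\end{proof}

Fix a smooth $\chi$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define an extension operator by
\[
\widehat{Ef}(y,\xi)=\chi(2y/L)\,e^{-\mu y}\hat f(\xi),\qquad\mu=|m|+\ep^{1/2}|k|.
\]
On its support $r'\le\ep^{1/2}$, and so $r'|k|\le\ep^{1/2}|k|\le\mu$. We also have $\mu^2-m^2\le2\mu\ep^{1/2}|k|$, and $\int_0^{L/2}r'\,dy\le\ep^{1/2}$. Integrating in $y$, mode by mode, gives
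\begin{gather}
\nn{Ef}\le C[(\mu+\Lambda^{-1})f],\qquad[Ef]_\infty+[D'Ef]_1\le C[f],\label{E1}\\
[(\partial_y^2+\partial_\theta^2)Ef]_1+[r'^2\partial_s^2Ef]_1\le C\big(\Lambda^{-1}[f]+\ep^{1/2}\|f\|\big).\label{E2}
\end{gather}

Now fix $t$ and consider the fluid domain with boundaries
\[
\Gamma^-=\{r=A^{1/2}e^{\eta(\theta,s)}\},\qquad\Gamma^+=X(\Gamma_*).
\]
Let $\Phi$ be the harmonic function in this domain with $\Phi\circ X=\psi$ and $\Phi-\bar\Phi=f$ on $\Gamma^-$. Put
\[
\mathscr W=D_1(\Phi-\bar\Phi)|_{\Gamma^-},\qquad\mathscr V=\nabla\Phi\circ X,\qquad\mathsf o=(X-\id,\psi-\Phi_*).
\]
We measure $\mathsf o$ in $\mathscr O^{7/2}_\rho$.

\begin{proposition}\label{ell}
There are $\rho_0,\delta_0,T>0$ with the following properties for $0<t\le T$. The maps $\mathscr W$ and $\mathscr V$ are affine in $f$ and extend holomorphically to $\|\eta\|<\delta_0$, $\|\mathsf o\|<\delta_0$, with
\begin{equation}\label{ell1}
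[\mathscr W]\le C(\|f\|+\|\mathsf o\|),\qquad\|\mathscr V\|_{\mathscr O^{5/2}_\rho}\le C(1+\|f\|).
\end{equation}
When $\mathsf o=0$, $\mathscr W=W[\eta]f$ is linear in $f$, and
\begin{equation}\label{ell2}
\big[(W[0]+|D_\theta|)f\big]\le C\big(\Lambda^{-1}[f]+\ep^{1/2}\|f\|\big),
\end{equation}
where $|D_\theta|$ is the multiplier $|m|$. For real data, $|D(\Phi-\bar\Phi)|\le C(\|f\|+\|\mathsf o\|)$ in the fluid within a fixed distance of $\gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1. Flattening.} Use the coordinate $y$ defined by $r=r'e^\zeta$, where $\zeta=\bar\eta+E\eta$. Then $\Gamma^-=\{y=0\}$, and
\[
D_1=\frac{\partial_y}{1+\zeta_y},\qquad D_2=\partial_\theta-\zeta_\theta D_1,\qquad D_3=e^\zeta\big(r'\partial_s-r'\zeta_sD_1\big).
\]
By \eqref{ab} and \eqref{E1},
\[
[\zeta]_\infty+[D'\zeta]_\infty+[D'\zeta]_1+[D'D'\zeta]_1\le C(\|\eta\|+\Lambda^{-1/2}).
\]
Let $\mathscr P_\eta$ denote $(rb)^2\Delta$ in these coordinates, and write $\mathscr P_\eta=\mathscr P+a^{ij}D_i'D_j'+a^iD_i'$. Each term of $a^i$ contains a factor $r'$, $D'\zeta$ or $D'D'\zeta$, and $\int_0^Lr'dy\le r_0$. So \eqref{metric} gives
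\[
[a^{ij}]_\infty+[a^i]_1\le C(r_0+\|\eta\|+\Lambda^{-1/2}).
\]
The coefficients are holomorphic in $\eta$. The constant does not depend on $r_0$ or $\rho_0$, since the coefficients in \eqref{metric} and $\bar\eta$ are holomorphic on fixed strips. We fix $r_0$ and $\delta_0$ so small that Lemma \ref{model} and a Neumann series invert $\mathscr P_\eta$, with zero boundary values, in the same norms. From here on, constants may depend on $r_0$.

\emph{Step 2. The far field.} Let $\chi_1(y)$ equal $1$ for $y\le L-2$ and $0$ for $y\ge L-1$. Given $\phi$ vanishing at $y=0,L$, set $S=\Delta(\chi_1\phi)-\chi_1\Delta\phi$. This function is supported in a shell at distance comparable to $r_0$ from $\gamma$. There $E\eta=0$, so the coordinates are real. Since $\phi=0$ at $y=L$, we have $|S|\le C\nn\phi$.

Let $\mathsf NS$ be the Newtonian potential, so that $-\Delta\mathsf NS=S$. Let $\mathsf H$ be given by Lemma \ref{outer} with $\Psi=V_0[Q]+\mathsf NS$. On $\mathcal K$, define
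\[
\Phi_{\rm far}=\mathsf NS+\mathsf H+V_0[Q]-\bar\Phi.
\]
This function is affine in $\phi$, and it vanishes when $\phi=0$ and $\mathsf o=0$. It is harmonic in a fixed neighborhood of $\gamma$, including on $\gamma$. Thus it extends to a fixed complex neighborhood of $\gamma$, where it is bounded by $C(\nn\phi+\|\mathsf o\|)$. Choose $\rho_0$ so small that Lemma \ref{outer} applies and $\gamma(s)$ stays well inside this neighborhood for $|\operatorname{Im}s|\le4\rho_0$.

Let $f_\circ$ be the trace of $\Phi_{\rm far}$ on $\Gamma^-$. Taylor expansion in $r$ gives
\[
\|f_\circ-\Phi_{\rm far}\circ\gamma\|+[D_1\Phi_{\rm far}|_{\Gamma^-}]\le C\ep(\nn\phi+\|\mathsf o\|).
\]
Since $\Phi_{\rm far}\circ\gamma$ does not depend on $\theta$, \eqref{E1} yields
\begin{equation}\label{far}
\nn{Ef_\circ}+[D_1\Phi_{\rm far}|_{\Gamma^-}]\le C\Lambda^{-1}(\nn\phi+\|\mathsf o\|).
\end{equation}
The same bound, without $\|\mathsf o\|$, holds for the part that is linear in $\phi$.

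\emph{Step 3. Matching.} By Step 1 and \eqref{far}, for small $T$ a Neumann series solves
\[
\mathscr P_\eta\phi=-\mathscr P_\eta E(f-f_\circ),\qquad\phi|_{y=0,L}=0.
\]
The solution is holomorphic in $(\eta,\mathsf o)$, and
\begin{equation}\label{phi}
\nn\phi\le C\big([\mathscr P_\eta Ef]_1+\|\mathsf o\|\big)\le C(\|f\|+\|\mathsf o\|).
\end{equation}
For real data we claim that
\begin{equation}\label{rep}
\Phi=V_0[Q]+\mathsf NS+\mathsf H+E(f-f_\circ)+\chi_1\phi .
\end{equation}
Indeed, $\chi_1=1$ on the support of $E(f-f_\circ)$, so the right side is harmonic in the sense of distributions. It equals $\psi$ on $\Gamma^+$. For $y\le L-2$ it equals $\bar\Phi+\Phi_{\rm far}+E(f-f_\circ)+\phi$, which is $\bar\Phi+f$ on $\Gamma^-$. This proves \eqref{rep}. It follows that
\[
\mathscr W=\frac{\partial_y\big(E(f-f_\circ)+\phi\big)}{1+\zeta_y}\Big|_{y=0}+D_1\Phi_{\rm far}|_{\Gamma^-},
\]
and $\mathscr V$ is the field of Lemma \ref{outer}. These formulas define the holomorphic extensions. Together with \eqref{far} and \eqref{phi}, they give \eqref{ell1} and the pointwise bound.

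\emph{Step 4. Comparison with the planar operator.} Let $\eta=0$ and $\mathsf o=0$. Then $\zeta=\bar\eta(s)$, so
\[
\mathscr P_0=\partial_y^2+\partial_\theta^2+e^{2\bar\eta}r'^2\partial_s^2+r'(\tilde c^{ij}D_i'D_j'+\tilde c^iD_i'),
\]
with coefficients bounded in $[\cdot]_\infty$. On the support of $Ef$ we have $r'\le\ep^{1/2}$. By \eqref{E1} and \eqref{E2}, $[\mathscr P_0Ef]_1$ is bounded by the right side of \eqref{ell2}. By \eqref{phi} and \eqref{far}, so are the contributions of $\phi$, $f_\circ$ and $\Phi_{\rm far}$ to $\mathscr W$. Finally, $\partial_yEf|_{y=0}$ is given by the multiplier $-|m|-\ep^{1/2}|k|$. This proves \eqref{ell2}.
\end{proof}

\section{Backward-in-time well-posedness}\label{sec4}

\subsection{Equations for the correction}
The unknown is $U=(\eta,\vartheta,\tilde X,\tilde\psi)$. The cavity wall is $\ell=Z:=\frac12\log A+\eta$, and
\[
f=Q\vartheta,\qquad X=\id+t^{1/2}\tilde X,\qquad\psi=\Phi_*+t^{1/2}\tilde\psi .
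\]
On $\Gamma^-$, put
\[
\bar v=D\bar\Phi/Q,\qquad v=D(\Phi-\bar\Phi)/Q,\qquad N=(1,-\eta_\theta,-rZ_s).
\]
The chain rule gives
\[
v_1=\mathscr W/Q,\qquad v_2=\vartheta_\theta-v_1\eta_\theta,\qquad v_3=r\partial_s(Q\vartheta)/Q-v_1rZ_s.
\]
The kinematic condition on $\Gamma^-$ is $Z_t=\nabla\Phi\cdot\nabla(\ell-Z)$, and
\[
f_t=\Phi_t-V[Q_t]+Z_t\mathscr W.
\]
Moreover $tQ/(rb)^2=\alpha e^{-2\eta}$ on $\Gamma^-$, and $tZ_t=\alpha+t\eta_t$. We let the points $X$ move with the fluid. By \eqref{metric}, problem \eqref{pot} then becomes
\begin{equation}\label{sys}
\begin{cases}
t\eta_t=-\alpha+\alpha e^{-2\eta}G(\bar v+v,N),\\[2pt]
t\vartheta_t=-\beta\vartheta-\dfrac tQ\big(V[Q_t]+gY_3\big)+\alpha e^{-2\eta}\Big(G(\bar v+v,N)v_1-\tfrac12G(\bar v+v,\bar v+v)\Big),\\[6pt]
t\tilde X_t=-\tfrac12\tilde X+t^{1/2}\mathscr V,\\[2pt]
t\tilde\psi_t=-\tfrac12\tilde\psi+t^{1/2}\big(\tfrac12\mathscr V\cdot\mathscr V-gX_3\big).
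\end{cases}
\end{equation}

Take $j=0$ in the weights. Let $\mathscr X_\rho$ be normed by $\|\eta\|+\|\vartheta\|+\|(\tilde X,\tilde\psi)\|_{\mathscr O^{7/2}_\rho}$. Let $\mathscr Y_\rho$ be normed by $[\eta]+[\vartheta]+\|(\tilde X,\tilde\psi)\|_{\mathscr O^{5/2}_\rho}$. By \eqref{cauchy},
\begin{equation}\label{loss}
\|U\|_{\mathscr X_{\rho'}}\le C(\rho-\rho')^{-1}\|U\|_{\mathscr Y_\rho},\qquad\rho'<\rho\le2\rho_0.
\end{equation}

Continuity and differentiability in $t$ are always understood after an arbitrarily small decrease of the radius. The inclusions $\mathscr X_\rho\subset\mathscr X_{\rho'}$ are compact, so for bounded families continuity follows from pointwise continuity. For real data the right side of \eqref{sys} is built from a classical Dirichlet problem, and is therefore continuous in $t$.

Define $\mathsf B\vartheta=Q^{-1}(W[0]+|D_\theta|)(Q\vartheta)$. Since $\Lambda^{1/2}Q$ and its inverse are bounded in $\mathscr B_{\rho_1}$, the operator $\mathsf B$ also satisfies the bound \eqref{ell2}. Set
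\[
\mathscr L(t)U=\Big(-2\alpha\eta-\alpha|D_\theta|\vartheta+\alpha\mathsf B\vartheta,\ \ \alpha\eta-\beta(\eta+\vartheta),\ \ -\tfrac12\tilde X,\ \ -\tfrac12\tilde\psi\Big).
\]

\begin{lemma}\label{rem}
System \eqref{sys} has the form $tU_t=\mathscr L(t)U+\mathfrak R(t,U)$, where $\|\mathfrak R(t,0)\|_{\mathscr X_{\rho_0}}\le Ct^{8\kappa}$. After decreasing $\delta_0$, the following holds. If $U,U'$ have norm at most $\delta\le\delta_0/2$ in $\mathscr X_\rho$, and $\rho'<\rho\le\rho_0$, then
\begin{equation}\label{lip}
\|\mathfrak R(t,U)-\mathfrak R(t,U')\|_{\mathscr X_{\rho'}}\le\frac{C(t^{8\kappa}+\delta)}{\rho-\rho'}\|U-U'\|_{\mathscr X_\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho\le2\rho_0$. By Proposition \ref{ell}, the right side of \eqref{sys} is a holomorphic map from the ball $\|U\|_{\mathscr X_\rho}<\delta_0$ to $\mathscr Y_\rho$. On this ball, each of the following is $O(t^{8\kappa})$:
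\begin{itemize}
\item $G-I$, $N_3$, $v_3$ and $tgY_3/Q$, since each contains a factor $r$ or $t$;
\item $\bar v-\mathbf e_1$, by \eqref{DV} and $D\Phi_*=O(r)$;
\item $tV[Q_t]/Q+\frac12\alpha-\beta\eta$, by \eqref{K2} at $\ell=Z$ and by \eqref{red};
\item $v_1-Q^{-1}W[\eta](Q\vartheta)$, which is $O(t^{1/2}\Lambda^{1/2})$ by \eqref{ell1} and Schwarz's lemma in $\mathsf o$;
\item the terms with the factor $t^{1/2}$ in the last two equations.
\end{itemize}
After these are removed, the first two right sides become
\[
-\alpha+\alpha e^{-2\eta}(1+v_1-v_2\eta_\theta)
\]
and
\[
-\beta(\eta+\vartheta)+\tfrac\alpha2(1-e^{-2\eta})+\alpha e^{-2\eta}\big(\tfrac12v_1^2-\tfrac12v_2^2-v_1v_2\eta_\theta\big),
\]
where now $v_1=Q^{-1}W[\eta](Q\vartheta)$. These expressions are uniformly bounded and vanish at $U=0$. Their linear parts are the first two components of $\mathscr LU$.

Thus $\mathfrak R$ is the sum of a holomorphic map of size $O(t^{8\kappa})$ and a bounded holomorphic map vanishing to second order at $U=0$. Cauchy's estimates and \eqref{loss} give the lemma.
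\end{proof}

\subsection{Time evolution of the energy functional}
Assume $\Lambda(T)^{-1/4}\le\rho_0/4$. For $\rho_0/2\le\rho\le\rho_0$, let $\|U\|_{t,\rho}$ denote the norm in $\mathscr X_{\rho-\Lambda(t)^{-1/4}}$.

\begin{lemma}\label{lin}
Let $T$ be small and $0<\lambda<t_1\le T$. Let $F$ be continuous on $[\lambda,t_1]$, with $\|F(t)\|_{t,\rho}$ bounded. Then $tU_t=\mathscr L(t)U+F$, $U(\lambda)=0$, has a unique solution, and
\begin{equation}\label{duh}
\|U(t)\|_{t,\rho}\le C\int_\lambda^tt^\kappa\tau^{-2\kappa}\|F(\tau)\|_{\tau,\rho}\,\frac{d\tau}\tau .
\end{equation}
\end{lemma}

\begin{proof}
The last two components are given by an explicit integral. For the first two, define
\begin{gather*}
w=\min\big\{(|m|+\kappa^2)^{1/2},\,t^{-\kappa}\big\},\qquad e_\xi=\big(|\hat\eta(\xi)|^2+w^2|\hat\vartheta(\xi)|^2\big)^{1/2},\\
\mathscr E(t)=\sum_\xi\omega_t(\xi)\,e_\xi,\qquad\omega_t(\xi)=\langle\xi\rangle\exp\big((\rho-\Lambda^{-1/4})|\xi|\big).
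\end{gather*}
Note that $\kappa\le w\le t^{-\kappa}$, and that $w$ is nonincreasing in $t$. We estimate the contributions to $t\mathscr E'$ in turn.

\emph{The constant-coefficient part.} Setting $\alpha=\frac12$, $\beta=0$ and $\mathsf B=0$ leaves
\[
t\hat\eta_t=-\hat\eta-\tfrac12|m|\hat\vartheta,\qquad t\hat\vartheta_t=\tfrac12\hat\eta.
\]
For this system,
\[
\tfrac12t\partial_te_\xi^2\le\tfrac12\big|w^2-|m|\big|\,|\hat\eta||\hat\vartheta|\le\frac{\big|w^2-|m|\big|}{4w}\,e_\xi^2\le\tfrac14\big(\kappa+t^\kappa|m|\big)e_\xi^2 .
\]
The last inequality is checked separately for the two possible values of $w$.

\emph{The variable coefficients.} Multiplication by $\alpha-\frac12$ or by $\beta$ preserves $m$, and so commutes with $w$. By \eqref{ab}, these terms contribute at most
\[
C\Lambda^{-1}\sum_\xi\omega_t\Big(1+w+\frac{|m|}w\Big)e_\xi\le C\sum_\xi\omega_t\big(\Lambda^{-1/2}+(\Lambda^{-3/2}+t^\kappa)|m|\big)e_\xi .
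\]
Here we used $w+|m|/w\le1+2|m|^{1/2}+t^\kappa|m|$ and $\Lambda^{-1}|m|^{1/2}\le\Lambda^{-1/2}+\Lambda^{-3/2}|m|$.

\emph{The remaining terms.} The operator $\mathsf B$ enters only the equation for $\eta$. By \eqref{ell2} with $j=1$, it contributes at most $C\sum_\xi\omega_t(\Lambda^{-1}+\ep^{1/2}\langle\xi\rangle)e_\xi$. The source contributes at most $t^{-\kappa}\|F\|_{t,\rho}$. The derivative of the weight contributes $-\frac14\Lambda^{-5/4}\sum_\xi\omega_t|\xi|e_\xi$.

For small $T$, this last term absorbs all the terms that grow with $\xi$. Hence
\[
t\mathscr E'\le\kappa\mathscr E+t^{-\kappa}\|F\|_{t,\rho}.
\]
Since $\|\eta\|+\|\vartheta\|\le C\mathscr E$, Gronwall's inequality gives \eqref{duh}.

The computation is rigorous for the Galerkin systems obtained by projecting onto $|\xi|\le n$. Their solutions converge along a subsequence in every smaller radius, and \eqref{duh} passes to the limit by Fatou's lemma. Applied at a smaller radius to the difference of two solutions, the same computation gives uniqueness.
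\end{proof}

\subsection{A uniform existence time}
The condition $U(\lambda)=0$ describes a regular state. The cavity is the tube $r^2<A(\lambda,s)$, the outer boundary is $\Gamma_*$, and the potential is $\bar\Phi(\lambda)$.

\begin{proposition}\label{unif}
There are $T,C_*>0$ such that, for every $\lambda\in(0,T)$, system \eqref{sys} has a real solution $U^\lambda$ on $[\lambda,T]$ with
\[
U^\lambda(\lambda)=0,\qquad\|U^\lambda(t)\|_{\mathscr X_{\rho_0/4}}\le C_*t^{7\kappa}.
\]
\end{proposition}

\begin{proof}
Let $U_0=0$, and let $U_{n+1}$ solve the problem of Lemma \ref{lin} with $F=\mathfrak R(t,U_n)$. Lemmas \ref{rem} and \ref{lin} give $\|U_1(t)\|_{t,\rho_0}\le C_1t^{7\kappa}$. For $\rho\ge\rho_0/2$, put
\[
d_n(t,\rho)=\rho_0-\rho-(2-2^{-n})t^\kappa.
\]
We claim that, for a suitable $C_2$ and small $T$, wherever $d_n>0$,
\begin{equation}\label{ind}
\|U_n(t)\|_{t,\rho}\le2C_1t^{7\kappa},\qquad\|(U_{n+1}-U_n)(t)\|_{t,\rho}\le\frac{C_1t^{7\kappa}(C_2t^{2\kappa})^n}{d_n(t,\rho)}.
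\end{equation}
This holds for $n=0$, since $d_0\le1$. Assume it for all indices below $n$.

Where $d_n>0$, we have $d_i\ge d_i-d_{i+1}=2^{-i-1}t^\kappa$ for $i<n$. If $C_2T^\kappa\le\frac18$, it follows that
\begin{equation}\label{geo}
\|(U_{i+1}-U_i)(t)\|_{t,\rho}\le2^{i+1}(C_2t^\kappa)^iC_1t^{7\kappa}\le2^{-i}C_1t^{7\kappa},\qquad1\le i<n.
\end{equation}
Summing gives the first bound in \eqref{ind}.

For $\tau\le t$, apply \eqref{lip} between the radii indexed by $\rho+\frac12d_n(\tau,\rho)$ and by $\rho$. At the larger radius $d_{n-1}\ge d_n=\frac12d_n(\tau,\rho)>0$, so the induction hypothesis and the bound just proved both apply. By \eqref{duh},
\begin{align*}
\|(U_{n+1}-U_n)(t)\|_{t,\rho}&\le C\int_\lambda^tt^\kappa\tau^{-2\kappa}\,\tau^{7\kappa}\,\frac{C_1\tau^{7\kappa}(C_2\tau^{2\kappa})^{n-1}}{d_n(\tau,\rho)^2}\,\frac{d\tau}\tau\\
&\le CC_1t^{12\kappa}(C_2t^{2\kappa})^{n-1}\int_0^t\frac{\tau^{\kappa-1}\,d\tau}{d_n(\tau,\rho)^2}
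\le\frac{CC_1t^{12\kappa}(C_2t^{2\kappa})^{n-1}}{\kappa\,d_n(t,\rho)}.
\end{align*}
The constant $C$ does not depend on $n$, $\lambda$ or $C_2$. Taking $C_2=C/\kappa$ proves \eqref{ind}.

If $2T^\kappa<\rho_0/2$, then every $d_n$ is positive at $\rho=\rho_0/2$. By \eqref{geo}, $U_n$ converges uniformly in $\mathscr X_{\rho_0/4}$. By \eqref{lip}, the limit solves \eqref{sys}.
\end{proof}

\section{Existence of the collapse singularity}\label{sec5}

\subsection{Proof of Theorem \ref{thm1}}
We prove the time-reversed statements. The theorem follows by applying them to $-\Phi_*$ and reversing time.

\step{Step 1. The limit $\lambda\to0$.}
By Proposition \ref{unif} and \eqref{sys}, the functions $U^\lambda$ are bounded in $\mathscr X_{\rho_0/4}$. They are also equicontinuous in smaller radii on compact subsets of $(0,T]$. By the Arzel\`a--Ascoli theorem, a sequence with $\lambda\to0$ converges locally uniformly in $\mathscr X_{\rho_0/8}$. The limit $U$ solves \eqref{sys} on $(0,T]$, and
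\begin{equation}\label{final}
\|U(t)\|_{\mathscr X_{\rho_0/8}}\le C_*t^{7\kappa}.
\end{equation}

The boundaries and the boundary values of $\Phi$ are real-analytic in space, and $C^1$ in time with values in every $C^l$. Thus $\Phi$ is $C^1$ in time up to the boundary, and the derivation of \eqref{sys} can be reversed to give \eqref{pot}. Problem \eqref{pot} is autonomous, and the Dirichlet problem depends smoothly on the domain and the data. Repeated differentiation therefore shows that the solution is smooth for $t>0$.

\step{Step 2. The boundary and the velocity.}
The outer boundary is $X(\Gamma_*)$, with $X-\id=O(t^{1/2})$ in an analytic norm. The cavity radius is $a=b\ep e^{\bar\eta+\eta}$. Together with \eqref{ab} and \eqref{final}, this gives (1), and shows that the boundaries are embedded and disjoint.

Near $\gamma$, \eqref{DV} and Proposition \ref{ell} give
\[
D\Phi=Q\mathbf e_1+O(\Lambda^{-1/2}r^{1/2}+r+t^{7\kappa}).
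\]
Since $Q=b^2\Lambda^{-1/2}+O(\Lambda^{-1})$ and $\Lambda^{-1/2}d^{-1/2}\le1+(\Lambda d)^{-1}$, we obtain
\begin{equation}\label{vel}
\nabla\Phi=\frac{b^2}{\Lambda^{1/2}}\,\frac\nu d+O\Big(1+\frac1{\Lambda d}\Big).
\end{equation}
Outside any fixed tube, every term of \eqref{rep} other than $\mathsf H$ has gradient $O(\Lambda^{-1/2})$. By Lemma \ref{outer}, $\mathsf H\circ\Theta-\Phi_*=O(\Lambda^{-1/2})$ in $H^4(\Omega_*)$. Hence $\nabla\Phi-\nabla\Phi_*\to0$ uniformly in the fluid outside that tube. This proves (2).

\step{Step 3. The energy.}
Fix a small $\bar d>0$. In $\{d<\bar d\}$, the volume element is $(1+O(d))\,d\,\mathrm dd\,\mathrm d\theta\,\mathrm d\mathcal H^1$. The main term in \eqref{vel} therefore carries, per unit length of $\gamma$, the energy
\[
\frac{\pi b^4}\Lambda\Big(\log\frac{\bar d}{b\ep}+O(1)\Big)\longrightarrow\frac{\pi b^4}2=\en .
\]
The cross term and the square of the error contribute $O(\bar d^2+\Lambda^{-1/2})$. Outside the tube we use Step 2. Letting $t\to0$ and then $\bar d\to0$ proves (3).

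\step{Step 4. The pressure.}
Let $V^t$ be defined like $V$, but with the Green function of the domain bounded by $\Gamma_t^+$. The function $\Phi_t-V^t[Q_t]$ is harmonic in $\Omega_t$. On $\Gamma^+_t$ it equals $-\frac12|\nabla\Phi|^2-gx_3=O(1)$.

On $\Gamma_t^-$, both $-\frac12|\nabla\Phi|^2$ and $V[Q_t]$ equal $-t^{-1}Q\,(\frac12\alpha+O(t^{7\kappa}))$. This follows from \eqref{final} and the list in the proof of Lemma \ref{rem}. By Lemma \ref{outer}, $V^t[Q_t]-V[Q_t]=O(t^{-1/2})$ on compact subsets of $\Omega_*$. The maximum principle now gives
\begin{equation}\label{pres}
|\Phi_t-V^t[Q_t]|\le Ct^{7\kappa-1}\quad\text{in }\Omega_t.
\end{equation}
We have $t\Lambda^{3/2}Q_t\to\frac12b^2$ and $\pi b^2=\sqrt{2\pi\en}$. Since $|\nabla\Phi|$ stays bounded away from $\gamma$, (4) follows. \qed

\subsection{Proof of Theorem \ref{thm2}}
For $t<0$, take the solution of Theorem \ref{thm1} with data $(\gamma^-,\en^-)$. For $t>0$, take the opening solution constructed above with data $(\gamma^+,\en^+)$ and $\Phi_*$. The normal velocity of the boundary is $u\cdot n$, and $p$ vanishes there. Hence the three equations hold in distributions on $\{t\ne0\}$, with no source in the energy equation.

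On either side of $t=0$, let $d$ denote the distance to the corresponding link. Then \eqref{vel}, Step 2, Lemma \ref{line} and \eqref{pres} give
\[
|u|\le C\Big(1+\frac1{\Lambda^{1/2}d}\Big),\qquad
|p|\le|u|^2+\frac{C(1+|\log d|)}{|t|\Lambda^{3/2}}+C|t|^{7\kappa-1}.
\]
In the fluid, $d\ge c|t|^{1/2}\Lambda^{-1/4}$. Consequently,
\[
\int_{\Omega_t}\big(|u|^3+|p|+|p||u|\big)\,dx\le C\big(|t|^{-1}\Lambda^{-3/2}+|t|^{7\kappa-1}\big),
\]
which is integrable across $t=0$. All the fluxes are therefore integrable in space and time.

As $t\to0$ from either side, $\varrho\to\mathbf 1_{\Omega_*}$ and $u\to\mathbf 1_{\Omega_*}\nabla\Phi_*$ in $L^1(\R^3)$. By Theorem \ref{thm1}(3) and its time-reversed version, the one-sided limits of $\mathcal E$ differ by $\en^+\mathcal H^1|_{\gamma^+}-\en^-\mathcal H^1|_{\gamma^-}$. Testing the equations on $\{|t|>\tau\}$ and letting $\tau\to0$ completes the proof. \qed

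\end{document}
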